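\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[breaklinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\len}{\mathrm{len}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cG}{\mathcal G}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{An upper bound on dimension reduction in $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$ and $\eps\in(0,1)$. Every $n$-point subset of $L_p$ embeds with distortion $1+\eps$ into $\ell_p^d$, where
$$\log d\le \frac{C_p}{\eps}\,(\log n)^{|1/p-1/2|}\log\log n\,.$$
For $p=1$, the same distortion can require $d\ge n^{1-O(\eps\log(1/\eps))}$.
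\end{abstract}

\maketitle

\section{Introduction}

Fix $p\in[1,\infty)$. The symbol $\ell_p^d$ stands for $\R^d$ with the $p$-norm, and $L_p$ for any real $L_p$ space over a $\sigma$-finite measure. Throughout, $p'=p/(p-1)$ and
$$a(p)=\left|\frac1p-\frac12\right|.$$
We prove the following.

\begin{theorem}\label{thm:main}
For each $p\in(1,\infty)$ there is a constant $C_p$ with this property. Let $\eps\in(0,1)$, and let $X\subseteq L_p$ have $n\ge3$ points. Then some map $F:X\to\ell_p^d$ satisfies
$$(1-\eps)\|x-y\|_p\le\|F(x)-F(y)\|_p\le\|x-y\|_p\qquad\text{for all }x,y\in X,$$
and
$$\log d\le\frac{C_p}{\eps}\,(\log n)^{a(p)}\log\log n\,.$$
\end{theorem}

Since $a(p)<\frac12$, dimension $e^{\sqrt{\log n}}$ suffices for all fixed $p>1$ and $\eps>0$ once $n$ is large. The first bound of the form $d=n^{o(1)}$ was obtained recently by OpenAI \cite{OAI26}. Its quantitative form is $\log d\le C_{p,\eps}(\log n)^{\gamma}$, with $\gamma=2-p$ for $p<2$ and $\gamma=1-2/p$ for $p>2$. Theorem~\ref{thm:main} divides this exponent by $2p$ in the first range and by $2$ in the second, up to the factor $\log\log n$. In particular, the exponent no longer tends to $1$ as $p\to1$ or $p\to\infty$.

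As usual, a map between metric spaces has \emph{distortion at most $D$} if, up to a common scale factor, it expands no distance and contracts none by more than a factor $D$.

\medskip

The problem goes back to Johnson and Lindenstrauss \cite{JL84}. They showed that $d=O(\eps^{-2}\log n)$ suffices for $p=2$, and asked about other spaces. For every $p$, dimension $\binom n2$ gives an isometry \cite{Ball90}. For $p\ne2$, linear maps need polynomial dimension even at constant distortion \cite{LMN05}. For general maps and $p>2$, Naor and Ren \cite{NR26} proved the lower bound $(\log n)^{p/2-o(1)}$.

For $p=1$, tree metrics embed in logarithmic dimension, and Lee and Moharrami \cite{LM13} determined the dependence on $\eps$ for stars up to a factor $\log(1/\eps)$. General subsets behave very differently. Brinkman and Charikar \cite{BC05} showed that distortion $D$ can require dimension $n^{\Omega(1/D^2)}$; see also \cite{LN04}. Andoni, Charikar, Neiman and Nguyen \cite{ACNN11} showed that distortion $1+\eps$ can require $n^{1-O(1/\log(1/\eps))}$, and Regev \cite{Regev13} derived both bounds from an entropy argument. In Section~\ref{sec:l1} we run his argument on a smaller point set and obtain the exponent $1-O(\eps\log(1/\eps))$. Let $\mathsf h$ denote the binary entropy function.

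\begin{theorem}\label{thm:l1}
Let $n\ge4$ be a power of two. There is an $n$-point subset of $\ell_1$ such that, for every $D\in[1,2)$, each of its embeddings into $\ell_1^d$ with distortion at most $D$ satisfies
$$2d+1\ge(n/2)^{1-\mathsf h(1-1/D)}\,.$$
\end{theorem}

The main step toward Theorem~\ref{thm:main} is an estimate for electrical flows. It also determines, up to a power of $\log\log n$, how well the cut space of a graph is complemented in $\ell_p$. Orient each edge $e$ from $e^-$ to $e^+$. The \emph{cut space} consists of the edge functions $e\mapsto f(e^+)-f(e^-)$. The next statement is proved in Section~\ref{sec:routing}.

\begin{corollary}\label{cor:routing}
Let $1<p<\infty$. For every graph on $n\ge3$ vertices with edge weights $w>0$, there is a linear projection onto the cut space whose norm on $L_p(w)$ is at most $C_p(\log n)^{a(p)}$. For infinitely many $n$, there is an unweighted $n$-vertex graph for which every such projection has norm at least $c_p(\log n/\log\log n)^{a(p)}$.
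\end{corollary}

The transposes of these projections are the linear oblivious routings for single-commodity flows, and the norm is the competitive ratio in the dual norm. Englert and R\"acke \cite{ER09} obtained the ratio $O(\log n)$, in the more general multicommodity setting.

Corollary~\ref{cor:routing} shows that the exponent in our projection estimate is optimal. We do not know whether the exponent in Theorem~\ref{thm:main} is optimal, and we do not settle the case of $p=1$ and large distortion.

\medskip

The outline of the proof is that of \cite{OAI26}. One views coordinates as gradients, truncates a scale-invariant family of gradients, repairs the result with a reweighted electrical projection, and samples. The logarithmic bound for that projection on $L_\infty$ rests on the localization of electrical flows. This is due to Schild, Rao and Srivastava \cite{SRS18}, and we use the entropy proof of Gurel-Gurevich, Nachmias and Sachdeva \cite{GNS26}. Interpolating that bound with $L_2$ gives the exponent $2a(p)$.

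There are two new steps. Lemma~\ref{lem:projection}(b) halves this exponent. Lemma~\ref{lem:truncation} truncates gradually, by a commutator estimate in the style of \cite{JRW86}. We also use Lemma~\ref{lem:riesz}, which is the obstacle-problem argument of Ouyang, Spector and Stockdale \cite{OSS26} written for graphs; we claim no novelty for it. Our descriptions of the details of \cite{OAI26,GNS26,OSS26}, including the value of $\gamma$ above, are from memory. No proof below depends on those papers.

\section{Proof of Theorem~\ref{thm:main}}

We first reduce the theorem to constructing a random bounded gradient with the correct $p$th moments. We then construct it using a projection onto the space of gradients. The projection is analyzed last. The notation $\lesssim$ hides factors that depend only on $p$.

Let $(V,E)$ be a connected graph on $n\ge2$ vertices, with oriented edges and lengths $\len(e)>0$. Put
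$$\nabla f(e)=\frac{f(e^+)-f(e^-)}{\len(e)},\qquad \cG=\{\nabla f: f\in\R^V\},\qquad H=6\log n\,.$$
Call a probability measure on $E$ \emph{positive} if it charges every edge. For Theorem~\ref{thm:main} we take the complete graph on $X$, with $\len(xy)=\|x-y\|_p$.

\begin{lemma}\label{lem:reduction}
Let $\eta\in(0,\frac14)$ and $M\ge1$. Suppose that for every positive probability measure $\lambda$ on $E$ there is a random $U\in\cG$ with $\|U\|_\infty\le M$ and
\begin{equation}\label{eq:goal}
\sum_{e}\lambda(e)\,\bigl|\E|U(e)|^p-1\bigr|\le\eta\,.
\end{equation}
Then a map $F$ as in Theorem~\ref{thm:main} exists with $\eps=4\eta$ and $d=\lceil M^{2p}\eta^{-2}\log n\rceil$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the convex hull of the vectors $(|U(e)|^p)_{e\in E}$ with $U\in\cG$ and $\|U\|_\infty\le M$. This set is compact. If it missed $[1-\eta,1+\eta]^E$, there would be $w$ with $\|w\|_1=1$ and $\min_{v\in\mathcal K}\langle w,v-\1\rangle>\eta$. After a small perturbation $w$ has no zero entry, and $\lambda=|w|$ contradicts \eqref{eq:goal}.

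Hence some random $U\in\cG$ bounded by $M$ has $|\E|U(e)|^p-1|\le\eta$ for all $e$. Take independent copies $\nabla f_1,\dots,\nabla f_d$. By Hoeffding's inequality and a union bound, with positive probability $\frac1d\sum_i|\nabla f_i(e)|^p\in[1-2\eta,1+2\eta]$ for all $e$. Now take $F=(d(1+2\eta))^{-1/p}(f_1,\dots,f_d)$.
\end{proof}

The next lemma is the heart of the argument. It holds for every connected graph and all lengths.

\begin{lemma}\label{lem:projection}
For every positive probability measure $\lambda$ on $E$ there is a probability measure $\mu\ge\lambda/2$ such that the orthogonal projection $P$ of $L_2(\mu)$ onto $\cG$ satisfies:
\begin{enumerate}
\item[(a)] $\|P\|_{L_\infty\to L_\infty}\le H$;
\item[(b)] $\|P\|_{L_q(\mu)\to L_q(\mu)}\le C(q_0)H^{a(q)}$ whenever $1<q_0<2$ and $q_0\le q\le q_0'$.
\end{enumerate}
Here $C(q_0)$ depends only on $q_0$.
\end{lemma}

We postpone the proof and deduce the theorem. Given $\lambda$, take $\mu$ and $P$ from the lemma and put $Q=\mathrm{Id}-P$.

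Write $X\subseteq L_p(\Omega)$. For $\xi\in\Omega$, let $f_\xi(x)=x(\xi)$, so that $\int|\nabla f_\xi(e)|^p\,d\xi=1$ for each $e$. On $\Omega\times(0,\infty)$ define
$$d\sigma=p\,r^{-p-1}\,d\xi\,dr,\qquad Z(\xi,r)=r\,\nabla f_\xi\in\cG\,.$$
Integrating first in $r$ gives, for every edge $e$,
\begin{equation}\label{eq:law}
\sigma\{|Z(e)|>s\}=s^{-p}\qquad(s>0)\,.
\end{equation}

Let $m\ge2$ be an even integer, to be chosen later, and set
$$\kappa=\max\left\{\log H,\frac2{p-1}\right\},\qquad R=e^\kappa,\qquad K=R^{2m}\,.$$
For $z\in\R$, define
$$T_j(z)=z\,\1_{\{|z|\le R^j\}},\qquad \phi=\frac1m\sum_{j=1}^m(T_{m+j}-T_j)\,.$$
These maps act on $\R^E$ coordinatewise. Note that $|\phi|\le K$, that $\phi(z)=0$ for $|z|\le R$, and that $|\phi(z)|\ge|z|/2$ for $R^{m/2}<|z|\le R^m$. By \eqref{eq:law}, the quantities $\sigma\{\phi(Z(e))\ne0\}\le1$ and
$$\beta=\left(\int|\phi(Z(e))|^p\,d\sigma\right)^{1/p}$$
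do not depend on $e$, and
\begin{equation}\label{eq:beta}
1\le(m\kappa)^{1/p}\lesssim\beta\le K\,.
\end{equation}
The vector $\phi(Z)$ need not be a gradient, but it is close to one.

\begin{lemma}\label{lem:truncation}
We have $\displaystyle\|Q\phi(Z)\|_{L_p(\mu\times\sigma)}\lesssim\frac{H^{a(p)}}m\,\beta$.
\end{lemma}

\begin{proof}
Put $A=H^{a(p)}$ and $q_\pm=p\pm1/\kappa$. These exponents lie in a compact subset of $(1,\infty)$ depending only on $p$. Also $a(q_\pm)\le a(p)+1/\kappa$ and $H^{1/\kappa}\le e$. By Lemma~\ref{lem:projection}(b), the norm of $Q$ on $L_{q_\pm}(\mu)$, raised to the power $q_\pm$, is therefore $\lesssim A^p$.

Since $QZ=0$, we can write
$$W_j:=Q\,T_j(Z)=-Q\,(Z-T_j(Z))\,.$$
By \eqref{eq:law}, for every edge $e$,
$$\int|T_j(Z(e))|^{q_+}\,d\sigma=p\kappa\exp(j),\qquad\int|Z(e)-T_j(Z(e))|^{q_-}\,d\sigma=p\kappa\exp(-j)\,.$$
Using the first expression for $W_j$ with $q_+$ and the second with $q_-$ gives
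\begin{equation}\label{eq:twonorms}
\int|W_j|^{q_\pm}\,d(\mu\times\sigma)\lesssim A^p\kappa\exp(\pm j)\,.
\end{equation}

For $i\in\mathbb Z$, let $W_{j,i}=|W_j|\,\1_{\{R^{j+i}\le|W_j|<R^{j+i+1}\}}$. Pointwise, $W_{j,i}^p$ is at most $\exp(-j-i)|W_j|^{q_+}$, and also at most $\exp(j+i+1)|W_j|^{q_-}$. So \eqref{eq:twonorms} yields
$$\|W_{j,i}\|_p^p\lesssim A^p\kappa\exp(-|i|)\,.$$
Fix $i$ and a point. The nonzero numbers among $W_{1,i},\dots,W_{2m,i}$ lie in distinct intervals between consecutive powers of $R\ge2$. Their sum is thus at most three times their maximum, whence
$$\Bigl\|\sum_{j=1}^{2m}W_{j,i}\Bigr\|_p^p\le3^p\sum_{j=1}^{2m}\|W_{j,i}\|_p^p\lesssim A^p\,m\kappa\exp(-|i|)\,.$$
The triangle inequality over $i$ gives $\|\sum_{j\le2m}|W_j|\|_p\lesssim A(m\kappa)^{1/p}$. Finally, $|Q\phi(Z)|\le\frac1m\sum_{j\le2m}|W_j|$, and \eqref{eq:beta} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
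We must pass from the infinite measure $\sigma$ to a probability measure. Let $\tau=(mHK)^{-\max\{p,p'\}}$. The set $\{\phi(Z)\ne0\}$ has finite measure. Take a Poisson process on it with intensity $\tau\sigma$, let $Z_1,Z_2,\dots$ be the values of $Z$ at its points, and put
$$Y=\sum_i\phi(Z_i)\,.$$
The number $N_e$ of indices $i$ with $\phi(Z_i(e))\ne0$ is Poisson, with a mean $\tau_0\le\tau$ that does not depend on $e$. Define $\widetilde Y(e)=Y(e)\1_{\{N_e=1\}}$. Then $\|\widetilde Y\|_\infty\le K$, and for each $e$,
\begin{gather}
\E|\widetilde Y(e)|^p=\exp(-\tau_0)\,\tau\beta^p=:\alpha^p,\label{eq:equal}\\
\E|Y(e)-\widetilde Y(e)|^p\le K^p\,\E\bigl[N_e^p\1_{\{N_e\ge2\}}\bigr]\lesssim K^p\tau^2\,.\label{eq:collide}
\end{gather}

Let $u\ge0$ be a bounded measurable function, and let $\Sigma$ be the sum of its values over the process. The Mecke formula gives
$$\E\Sigma^p=\tau\int u\,\E(u+\Sigma)^{p-1}\,d\sigma\le2^{p-1}\left(\tau\int u^p\,d\sigma+\|\Sigma\|_p^{p-1}\,\tau\int u\,d\sigma\right).$$
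Hence $\|\Sigma\|_p\lesssim(\tau\int u^p\,d\sigma)^{1/p}+\tau\int u\,d\sigma$. Apply this to $u=|(Q\phi(Z))(e)|$, for which $\int u\,d\sigma\le(1+H)K$ by Lemma~\ref{lem:projection}(a). Averaging over $e$ and using Lemma~\ref{lem:truncation},
$$\|QY\|_{L_p(\mu\times\pr)}\lesssim\tau^{1/p}\,\frac{H^{a(p)}}m\,\beta+\tau HK\,.$$
The norm of $Q$ on $L_p(\mu)$ is $\lesssim H$, so \eqref{eq:collide} gives $\|Q(Y-\widetilde Y)\|_{L_p(\mu\times\pr)}\lesssim HK\tau^{2/p}$. Since $\alpha\gtrsim\tau^{1/p}\beta$ and $\beta\gtrsim1$,
\begin{equation}\label{eq:error}
\frac{\|Q\widetilde Y\|_{L_p(\mu\times\pr)}}\alpha\lesssim\frac{H^{a(p)}}m+HK\bigl(\tau^{1/p'}+\tau^{1/p}\bigr)\lesssim\frac{H^{a(p)}}m\,.
\end{equation}

Let $\eta=\eps/4$ and $\delta=\eta/(p2^p)$. Choose $m$ to be a sufficiently large multiple of $H^{a(p)}/\eps$, rounded up to an even integer, so that the left side of \eqref{eq:error} is at most $\delta$. Put
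$$U=P\widetilde Y/\alpha\in\cG,\qquad M=HK/\alpha\ge1\,.$$
Then $\|U\|_\infty\le M$, and $M$ does not depend on $\lambda$. Let $t(e)=(\E|U(e)|^p)^{1/p}$. By \eqref{eq:equal} and \eqref{eq:error}, we have $\|t-1\|_{L_p(\mu)}\le\delta$. Since $|t^p-1|\le p|t-1|(1+|t-1|)^{p-1}$, H\"older's inequality gives
$$\sum_e\lambda(e)|t(e)^p-1|\le2\sum_e\mu(e)|t(e)^p-1|\le2p\delta(1+\delta)^{p-1}\le\eta\,.$$
So Lemma~\ref{lem:reduction} applies. Each of $\log H$, $\log K$, $\log(1/\tau)$ and $\log(1/\eta)$ is $\lesssim m\kappa$. Therefore
$$\log d\lesssim m\kappa\lesssim\eps^{-1}(\log n)^{a(p)}\log\log n\,.\qedhere$$
\end{proof}

It remains to prove Lemma~\ref{lem:projection}. For a positive probability measure $\mu$ on $E$, define a probability measure on $V$ by
$$\rho(x)=\frac12\sum_{e\ni x}\mu(e)\,.$$
Norms and inner products of vertex functions refer to $\rho$, and those of edge functions to $\mu$. Let $\Delta=\nabla^*\nabla$ and $B=\Delta^{1/2}$. Their inverses are taken on functions of mean zero and extended by zero on constants. Then $P=\nabla\Delta^{-1}\nabla^*$.

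The operator $-\Delta$ generates a reversible Markov chain on $V$. We write
$$e^{-t\Delta}f(x)=\sum_zh_t(x,z)f(z)\rho(z),$$
where $h_t$ is symmetric, and positive for $t>0$. The semigroup $e^{-sB}$ is also symmetric and Markov, by the subordination formula
\begin{equation}\label{eq:subord}
e^{-sB}=\int_0^\infty\theta_s(t)\,e^{-t\Delta}\,dt,\qquad\theta_s(t)=\frac s{2\sqrt\pi}\,t^{-3/2}e^{-s^2/4t}\,.
\end{equation}
Direct calculation gives
\begin{equation}\label{eq:theta}
\int_0^\infty s\,\theta_s(t)\,ds=1,\qquad\theta_s(t)\le\min\{s^{-2},\,s\,t^{-3/2}\}\,.
\end{equation}

We use three classical facts. Their constants do not depend on the graph.
\begin{enumerate}
\item[(F1)] \emph{The maximal ergodic theorem} \cite[Section VIII.7]{DS58}. For $f\ge0$ and $y>0$,
$$\rho\Bigl\{\sup_{T>0}\frac1T\int_0^Te^{-t\Delta}f\,dt>y\Bigr\}\le\frac{C\|f\|_1}y\,.$$
\item[(F2)] \emph{The Littlewood--Paley--Stein inequality} \cite[Chapter IV]{Stein70}. For $1<q<\infty$ and $g$ of mean zero,
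$$C_q^{-1}\|g\|_q\le\Bigl\|\Bigl(\int_0^\infty|Be^{-sB}g|^2\,s\,ds\Bigr)^{1/2}\Bigr\|_q\le C_q\|g\|_q\,.$$
\item[(F3)] \emph{Marcinkiewicz interpolation.} If a sublinear operator has norm at most $1$ on $L_2$ and weak type $(1,1)$ with constant $N$, then its norm on $L_q$ is at most $C_qN^{2/q-1}$ for $1<q<2$.
\end{enumerate}

For an edge $e$ and a vertex $z$, put
$$k_t(e,z)=\frac{h_t(e^+,z)-h_t(e^-,z)}{\len(e)},\qquad\bar h_t(e,z)=\frac{h_t(e^+,z)+h_t(e^-,z)}2\,.$$
For every $\omega\in\R^E$ and $z\in V$,
\begin{equation}\label{eq:kernel}
(e^{-t\Delta}\nabla^*\omega)(z)=\sum_e\mu(e)\omega(e)k_t(e,z),\qquad\sum_e\mu(e)\bar h_t(e,z)=1\,.
\end{equation}
Define
\begin{align*}
I_\mu(e)&=\int_0^\infty\sum_z\rho(z)\,\frac{k_t(e,z)^2}{\bar h_t(e,z)}\,dt,\\
J_\mu(e)&=2\int_0^\infty\sum_z\rho(z)\,|k_t(e,z)|\sum_{e'}\mu(e')|k_t(e',z)|\,dt\,.
\end{align*}
From $P=2\int_0^\infty\nabla e^{-t\Delta}e^{-t\Delta}\nabla^*\,dt$ and \eqref{eq:kernel} we get
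\begin{equation}\label{eq:infty}
\|P\|_{L_\infty\to L_\infty}\le\max_eJ_\mu(e)\,.
\end{equation}

\begin{lemma}\label{lem:weights}
For every positive probability measure $\lambda$ there is a probability measure $\mu\ge\lambda/2$ with $I_\mu(e)+J_\mu(e)\le H$ for all $e$.
\end{lemma}

\begin{proof}
First let $\mu$ be any positive probability measure. Fix $z$ and write $h=h_t(\cdot,z)$. For $u,v>0$ we have $2(u-v)^2/(u+v)\le(u-v)(\log u-\log v)$. Hence
$$\sum_e\mu(e)\frac{k_t(e,z)^2}{\bar h_t(e,z)}\le\langle\nabla h,\nabla\log h\rangle=-\frac d{dt}\langle h,\log h\rangle\,.$$
The quantity $\langle h,\log h\rangle$ tends to $\log(1/\rho(z))$ as $t\to0$, and to $0$ as $t\to\infty$. It follows that
$$\sum_e\mu(e)I_\mu(e)\le\sum_z\rho(z)\log\frac1{\rho(z)}\le\log n\,.$$
By Cauchy--Schwarz and \eqref{eq:kernel},
$$\Bigl(\sum_e\mu(e)|k_t(e,z)|\Bigr)^2\le\sum_e\mu(e)\frac{k_t(e,z)^2}{\bar h_t(e,z)},$$
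so $\sum_e\mu(e)J_\mu(e)\le2\log n$. Thus $\Phi_\mu=I_\mu+J_\mu$ has $\mu$-average at most $3\log n$.

On the compact set of probability measures $\mu\ge\lambda/2$, the spectral gap of $\Delta$ and $\min\rho$ are bounded away from zero. So $k_t$ is bounded and decays exponentially in $t$, uniformly on this set. Also $k_t^2/\bar h_t\le2|k_t|/\len(e)$. By dominated convergence, $\Phi_\mu$ is continuous in $\mu$ there.

Map each probability measure $\nu$ on $E$ to the point of the probability simplex nearest to $\nu+\Phi_{(\lambda+\nu)/2}$ in the Euclidean norm. Brouwer's theorem gives a fixed point $\nu$. Put $\mu=(\lambda+\nu)/2$. The fixed-point condition says that $\nu$ is supported on the edges maximizing $\Phi_\mu$. Therefore
$$\max_e\Phi_\mu(e)=\sum_e\nu(e)\Phi_\mu(e)\le2\sum_e\mu(e)\Phi_\mu(e)\le6\log n\,.\qedhere$$
\end{proof}

We now factor $P=(\nabla B^{-1})(B^{-1}\nabla^*)$. For $q<2$, the first factor turns out to be bounded independently of $n$, so only the second contributes a power of $H$.

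\begin{lemma}\label{lem:riesz}
For every positive $\mu$ and $1<q<2$, we have $\|\nabla B^{-1}g\|_q\le C_q\|g\|_q$ for all $g\in\R^V$.
\end{lemma}

\begin{proof}
The operator $\nabla B^{-1}$ is a contraction on $L_2$. By (F3), it suffices to show that
$$\mu\{|\nabla B^{-1}g|>y\}\le3\|g\|_1/y\qquad(y>0)\,.$$
We may assume $y>\|g\|_1$. Then the convex function
$$u\mapsto\tfrac12\langle Bu,u\rangle-\langle g,u\rangle+y\|u\|_1$$
is coercive, since $B$ is positive definite on functions of mean zero and $\|u\|_1\ge|\langle u,\1\rangle|$. Let $u$ be a minimizer and put $b=g-Bu$. Optimality gives $|b|\le y$ everywhere, and $b=y\sgn u$ on $\{u\ne0\}$.

Let $v=\sgn b$. If $u(x)>u(x')$, then $u(x)>0$ or $u(x')<0$, and in either case $v(x)\ge v(x')$. Since $-B$ generates a symmetric Markov semigroup, $\langle Bu,v\rangle$ is a nonnegative combination of the products $(u(x)-u(x'))(v(x)-v(x'))$. So $\langle Bu,v\rangle\ge0$, and
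$$\|b\|_1=\langle g,v\rangle-\langle Bu,v\rangle\le\|g\|_1\,.$$
Consequently $\rho\{u\ne0\}\le\|g\|_1/y$ and $\|b\|_2^2\le y\|g\|_1$.

Now $\nabla B^{-1}g=\nabla B^{-1}b+\nabla u$. The last term vanishes outside the edges meeting $\{u\ne0\}$, and these have measure at most $2\rho\{u\ne0\}$. Chebyshev's inequality gives $\mu\{|\nabla B^{-1}b|>y\}\le\|g\|_1/y$, which finishes the proof.
\end{proof}

\begin{lemma}\label{lem:square}
Suppose $I_\mu(e)\le H$ for all $e$. For $1<q<2$ and $\omega\in\R^E$, we have $\|B^{-1}\nabla^*\omega\|_q\le C_qH^{a(q)}\|\omega\|_q$.
\end{lemma}

\begin{proof}
Define a sublinear operator by
$$S\omega(z)=\Bigl(\int_0^\infty|(e^{-sB}\nabla^*\omega)(z)|^2\,s\,ds\Bigr)^{1/2}\,.$$
Applying (F2) to $g=B^{-1}\nabla^*\omega$ gives $\|B^{-1}\nabla^*\omega\|_q\le C_q\|S\omega\|_q$. The spectral theorem gives $\|S\omega\|_2=\frac12\|P\omega\|_2\le\|\omega\|_2$. By (F3), it is enough to show that $S$ has weak type $(1,1)$ with constant $O(\sqrt H)$.

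Put
$$\bar\omega(x)=\frac1{2\rho(x)}\sum_{e\ni x}\mu(e)|\omega(e)|,\qquad\Gamma_t(z)=\sum_e\mu(e)|\omega(e)|\frac{k_t(e,z)^2}{\bar h_t(e,z)}\,.$$
Then $\|\bar\omega\|_1=\|\omega\|_1$ and $\sum_e\mu(e)|\omega(e)|\bar h_t(e,z)=e^{-t\Delta}\bar\omega(z)$. Use \eqref{eq:subord} and \eqref{eq:kernel}, and apply Cauchy--Schwarz jointly in $t$ and $e$:
$$|(e^{-sB}\nabla^*\omega)(z)|^2\le e^{-sB}\bar\omega(z)\int_0^\infty\theta_s(t)\Gamma_t(z)\,dt\,.$$
Integrating against $s\,ds$ and using \eqref{eq:theta}, we obtain the pointwise bound
\begin{equation}\label{eq:product}
(S\omega)^2\le\omega^*\,\Gamma,\qquad\text{where}\quad\omega^*=\sup_{s>0}e^{-sB}\bar\omega,\quad\Gamma=\int_0^\infty\Gamma_t\,dt\,.
\end{equation}

By hypothesis, $\|\Gamma\|_1=\sum_e\mu(e)|\omega(e)|I_\mu(e)\le H\|\omega\|_1$. The majorant of $\theta_s$ in \eqref{eq:theta} is nonincreasing in $t$ and has integral $3$. Hence $\omega^*$ is at most three times the maximal function of $\bar\omega$ in (F1). So \eqref{eq:product} gives, for every $y>0$,
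$$\rho\{S\omega>y\}\le\rho\{\omega^*>y/\sqrt H\}+\rho\{\Gamma>y\sqrt H\}\le\frac{C\sqrt H\,\|\omega\|_1}y\,.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:projection}]
Take $\mu$ from Lemma~\ref{lem:weights}. Part (a) follows from \eqref{eq:infty}. Lemmas~\ref{lem:riesz} and~\ref{lem:square} give part (b) at $q=q_0$. Since $P$ is a contraction on $L_2(\mu)$, and $a(q)$ is affine in $1/q$ for $q\le2$, the Riesz--Thorin theorem extends the bound to $q_0\le q\le2$. The range $2\le q\le q_0'$ follows because $P$ is self-adjoint.
\end{proof}

\section{Nearly isometric embeddings into $\ell_1^d$}\label{sec:l1}

The example is a subset of the usual Hamming realization of the diamond graph. It is obtained by recursing along a single path.

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
Write $n=2^{k+1}$. For $0\le t\le2^k$, let $x_t\in\{0,1\}^{2^k}$ be the indicator of $\{1,\dots,t\}$. For each dyadic interval $I=(s,t]\subseteq(0,2^k]$ of length at least $2$, with midpoint $c$, let $y_I=x_s+x_t-x_c$. These are $n$ points in all, and
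$$\|y_I-x_c\|_1=|I|,\qquad\|y_I-x_s\|_1=\|y_I-x_t\|_1=|I|/2\,.$$

Let $F$ be an embedding into $\ell_1^d$ that expands no distance and contracts none by more than $D$. The point $z=\frac12(F(x_s)+F(x_t))$ is within $|I|/2$ of $F(y_I)$. Hence $\|F(x_c)-z\|_1\ge|I|/D-|I|/2$.

Put $u_i=F(x_i)-F(x_{i-1})$, and let $u_-$ and $u_+$ be the averages of the $u_i$ over the two halves of $I$. Since $F(x_c)-z=\frac{|I|}4(u_--u_+)$,
\begin{equation}\label{eq:halves}
\|u_--u_+\|_1\ge4/D-2\,.
\end{equation}

As in \cite{Regev13}, encode $u_i$ as a probability vector $\nu_i\in\R^{2d+1}$ by listing its positive part, its negative part, and $1-\|u_i\|_1$. The vector $u_i$ is recovered from $\nu_i$ by a fixed linear contraction of $\ell_1$. By \eqref{eq:halves}, the averages of the $\nu_i$ over the two halves of $I$ are at total variation distance at least $2/D-1$.

Choose $i\in\{1,\dots,2^k\}$ uniformly, and draw $W$ from $\nu_i$. Let $b_1,\dots,b_k$ be the binary digits of $i-1$, most significant first. Given $b_1,\dots,b_{j-1}$ and $W$, one can guess $b_j$ with error probability at most $1-1/D$. By Fano's inequality and the chain rule for mutual information,
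$$\log_2(2d+1)\ge\sum_{j=1}^k\mathrm I(b_j;W\mid b_1,\dots,b_{j-1})\ge k\bigl(1-\mathsf h(1-1/D)\bigr)\,.\qedhere$$
\end{proof}

\section{Extension to oblivious routing}\label{sec:routing}

Corollary~\ref{cor:routing} is the combination of the next two lemmas.

\begin{lemma}
For every graph on $n\ge2$ vertices with weights $w>0$, some projection onto the cut space has norm $\lesssim(\log n)^{a(p)}$ on $L_p(w)$.
\end{lemma}

\begin{proof}
Treating components separately, we may assume that the graph is connected and that $w$ is a probability measure. The quantity $\E\|\Pi\omega\|_{L_p(w)}^p$ is convex in the projection $\Pi$ and linear in the law of $\omega$. The laws on the unit sphere of $L_p(w)$ form a compact convex set. By the minimax theorem, we may therefore choose $\Pi$ after the law of $\omega$ is given.

Define $\len(e)^p=\frac12(1+\E|\omega(e)|^p)$ and $\lambda(e)=w(e)\len(e)^p$. Then $\lambda$ is a positive probability measure. Take $\mu$ and $P$ from Lemma~\ref{lem:projection}, and put $\Pi\omega=\len\cdot P(\omega/\len)$. This is a projection onto the cut space. Since $\E|\omega(e)/\len(e)|^p\le2$ for all $e$,
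$$\E\|\Pi\omega\|_{L_p(w)}^p\le2\,\E\|P(\omega/\len)\|_{L_p(\mu)}^p\lesssim H^{p\,a(p)}\,.\qedhere$$
\end{proof}

For the lower bound we discretize a badly complemented subspace built from a Hadamard matrix, as in Sobczyk \cite{Sob41}. The averaging argument is of the type used for Lipschitz extension in \cite{JL84}.

\begin{lemma}
Let $k\ge4$ be a power of $4$. There is an unweighted graph on $n\ge2^k$ vertices, with $\log n\lesssim k\log k$, for which every projection onto the cut space has $\ell_p$ norm at least $k^{a(p)}/5$.
\end{lemma}

\begin{proof}
Let $r=\sqrt k$, and let $O$ be a symmetric orthogonal $k\times k$ matrix with entries $\pm1/r$. For any operator $A$ on $\ell_p^k$,
\begin{equation}\label{eq:trace}
|\tr(OA)|\le k^{1-a(p)}\|A\|\,.
\end{equation}
For $p\le2$ this holds because $\tr(OA)=\sum_i\langle Oe_i,Ae_i\rangle$ and $\|Oe_i\|_{p'}=k^{-a(p)}$. For $p\ge2$, take transposes.

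Put $s_i=re_i$ and $s_{k+i}=rOe_i$ for $1\le i\le k$. The vertex set is $\{1,\dots,N\}^k$, where $N=k^C$ and $C$ is a large integer depending on $p$. The edges are the pairs $(x,x+s_i)$ in this box, for $1\le i\le2k$. Let $V_0=\{x:2r<x_j\le N-2r\text{ for all }j\}$, so that $|V_0|\ge N^k/2$.

Let $\Pi$ be a projection onto the cut space, of norm $\Lambda$. For $v\in\R^{2k}$, let $\hat v$ equal $v_i$ on every edge in direction $s_i$. Define
$$(Tv)_i=\frac1{|V_0|}\sum_{x\in V_0}(\Pi\hat v)(x,x+s_i)\,.$$
By Jensen's inequality, $\|T\|\le2\Lambda$ on $\ell_p^{2k}$. Write $Tv=(T'v,T''v)\in\R^k\times\R^k$, and $T'(u,u')=A_1u+A_2u'$. If $v=(u,Ou)$, then $\hat v$ is the edge increment of $x\mapsto\langle u,x\rangle/r$, so $Tv=v$. Thus
\begin{equation}\label{eq:identity}
A_1+A_2O=\mathrm{Id}\,.
\end{equation}

The relation $r\,s_{k+i}=\sum_j(rO_{ij})s_j$ describes a closed walk with $r+k\le2k$ steps. The walk stays within $\ell_\infty$ distance $r$ of its starting point, and the signed sum of $\Pi\hat v$ along it is zero. Average this identity over starting points in $V_0$. Each step contributes an average over a translate of $V_0$, whose symmetric difference with $V_0$ has relative size at most $\delta=2kr/(N-4r)$. By H\"older's inequality, replacing the translate with $V_0$ changes that average by at most $2\delta^{1/p'}\Lambda\|v\|_p$. Therefore, for $C$ large,
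$$\|T''v-OT'v\|_p\le4k^2\delta^{1/p'}\Lambda\|v\|_p\le\Lambda\|v\|_p\,.$$
It follows that $\|OA_1\|\le3\Lambda$, while $\|A_2\|\le2\Lambda$. Taking traces in \eqref{eq:identity} and using \eqref{eq:trace},
$$k=\tr(O\cdot OA_1)+\tr(OA_2)\le5\Lambda\,k^{1-a(p)}\,.\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACNN11} A. Andoni, M. Charikar, O. Neiman, and H. L. Nguyen. Near linear lower bound for dimension reduction in $\ell_1$. In \emph{FOCS}, 2011.

\bibitem{Ball90} K. Ball. Isometric embedding in $\ell_p$-spaces. \emph{European J. Combin.}, 11, 1990.

\bibitem{BC05} B. Brinkman and M. Charikar. On the impossibility of dimension reduction in $\ell_1$. \emph{J. ACM}, 52, 2005.

\bibitem{DS58} N. Dunford and J. T. Schwartz. \emph{Linear Operators, Part I}. Interscience, 1958.

\bibitem{ER09} M. Englert and H. R\"acke. Oblivious routing for the $L_p$-norm. In \emph{FOCS}, 2009.

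\bibitem{GNS26} O. Gurel-Gurevich, A. Nachmias, and S. Sachdeva. A tight bound on localization of electrical flows. Preprint, 2026.

\bibitem{JRW86} B. Jawerth, R. Rochberg, and G. Weiss. Commutator and other second order estimates in real interpolation theory. \emph{Ark. Mat.}, 24, 1986.

\bibitem{JL84} W. B. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.}, 26, 1984.

\bibitem{LMN05} J. R. Lee, M. Mendel, and A. Naor. Metric structures in $L_1$: dimension, snowflakes, and average distortion. \emph{European J. Combin.}, 26, 2005.

\bibitem{LM13} J. R. Lee and M. Moharrami. A lower bound on dimension reduction for trees in $\ell_1$. arXiv preprint, 2013.

\bibitem{LN04} J. R. Lee and A. Naor. Embedding the diamond graph in $L_p$ and dimension reduction in $L_1$. \emph{Geom. Funct. Anal.}, 14, 2004.

\bibitem{NR26} A. Naor and K. Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079, 2026.

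\bibitem{OAI26} OpenAI. Subpolynomial dimension reduction in $L_p$. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{OSS26} Y. Ouyang, D. Spector, and C. B. Stockdale. A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform. Preprint, 2026.

\bibitem{Regev13} O. Regev. Entropy-based bounds on dimension reduction in $L_1$. \emph{Israel J. Math.}, 195, 2013.

\bibitem{SRS18} A. Schild, S. Rao, and N. Srivastava. Localization of electrical flows. In \emph{SODA}, 2018.

\bibitem{Sob41} A. Sobczyk. Projections in Minkowski and Banach spaces. \emph{Duke Math. J.}, 8, 1941.

\bibitem{Stein70} E. M. Stein. \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}. Princeton University Press, 1970.

\end{thebibliography}

\end{document}
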